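\documentclass[notitlepage,11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}{Condition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\II}{\mathbb{I}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\Ir}{\mathbf{1}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\df}{:=}
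\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}

\begin{document}

\title[Uniqueness for the Skorokhod problem]
{On uniqueness for the Skorokhod problem in the orthant: an exact criterion and its undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, in every dimension, the reflection matrices $R$ for which the Skorokhod problem in $\Rd_+$ has exactly one solution for each continuous input. This happens if and only if $R$ is nonsingular and no product of the $d$ oblique projections associated with $R$ has an eigenvalue outside the closed unit disc. We also characterize uniqueness of the constrained path alone, for possibly singular $R$. The proof uses the gauge of a convex body as a test function. We then show that the criterion has no finite substitute: in a fixed dimension, uniqueness is an undecidable property of a rational matrix $R$, and the set of matrices with this property is not semialgebraic.
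\end{abstract}

\subjclass[2020]{60K25, 34A60, 15A60, 03D35}
\keywords{Skorokhod problem, oblique reflection, convex body, products of projections, Gauss--Seidel iteration, undecidability.}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this article is to find all matrices $R$ for which the Skorokhod problem $z=f+Ry$ in the orthant $\Rd_+$ (Definition~\ref{D-SP}) is uniquely solvable for every continuous input $f$. For such a matrix the reflection map $f\mapsto(z,y)$ is well defined. This map is the basis of the pathwise construction of reflected Brownian motion and of the continuous mapping approach to queueing networks in heavy traffic.

Existence is well understood. A solution exists for every input exactly when $R$ is completely-$\calS$ \cite{BEK}, and the same condition gives existence and uniqueness in law for Brownian input \cite{TW}. Uniqueness for every input is a different matter. Normalize $R$ to have unit diagonal and put $Q=\II-R$. The contraction argument of Harrison and Reiman \cite{HR} gives uniqueness when the spectral radius of $|Q|$ is less than one; see \cite{W}. More general sufficient conditions, which also give Lipschitz continuity, are due to Dupuis and Ishii \cite{DI}, Dupuis and Ramanan \cite{DR}, and Krej\v{c}\'{\i} and Vladimirov \cite{KV}. In the other direction, all principal minors of $R$ must be positive, and examples of Mandelbaum \cite{M} and of Bernard and El Kharroubi \cite{BEK} show that this is not enough. Bass and Burdzy \cite{BB} completed the classification for $d=2$. In the critical case, where $|Q|$ has spectral radius one, they also treated Brownian input in all dimensions. For $d\geq3$ we know of no earlier necessary and sufficient condition on $R$, other than restatements of the problem such as Lemma~\ref{L-diff} below.

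We give such a condition in Theorem~\ref{Thm-main}(a),(b). It says that the only obstructions to uniqueness are a linear degeneracy and a spiral that leaves the origin by visiting the faces in a periodic order. The deterministic critical case is then settled in every dimension (Corollary~\ref{Cor}). The condition consists of infinitely many inequalities, and one may hope to replace them by a finite test, as for existence. Theorem~\ref{Thm-main}(c) shows that this is impossible, even among positive definite matrices.

Our starting point is the test function of Biswas, Ishii, Saha and Wang \cite[Theorem~4.2]{BISW}, which descends from the convex set of \cite{DI}. To compare viscosity solutions of an HJB equation with controlled reflection, they build a convex body at whose normals the $i$th boundary operator has the sign of $x_i$, and they evaluate its squared gauge at a difference of two points. We show that, for an irreducible matrix, a body with this sign property exists whenever uniqueness holds. Two changes are needed. The body is generated by the projections associated with $R$, instead of being written down explicitly. Moreover its corners cannot be rounded off (Remark~\ref{R-corner}), so a good normal has to be selected by a fixed point argument.

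These projections appear in \cite{KV}. Their link with the stability of asynchronous iterations goes back, as far as we know, to unpublished work of Kozyakin, Mandelbaum and Vladimirov, which we have not been able to consult. For general finite families of matrices, Kozyakin \cite{K} proved that stability is not a semialgebraic property, and Blondel and Tsitsiklis \cite{BT} proved that it is undecidable whether the joint spectral radius is at most one; see \cite{BC} for fixed dimension. These results do not apply here, because our generators are projections that update one coordinate at a time in an arbitrary order. The main work in (c) is to force these updates to synchronize.

Section~\ref{S-main} states the results. Section~\ref{S-uni} proves the criterion, taking the test function for granted, and Section~\ref{S-test} constructs that function. Section~\ref{S-und} proves undecidability. A standard encoding of Post's correspondence problem is left to the Appendix.

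\medskip
{\bf Notations:} We write $\calI=\{1,\ldots,d\}$, $e_i$ for the coordinate vectors, $\Ir=(1,\ldots,1)$, and $\II$ for the identity matrix. The maximum norm of a vector and the induced matrix norm are both written $\norm{\cdot}$. The mean of the entries of a vector $x$ is $\av{x}$. Positive and negative parts $x^\pm$, and the absolute value $|Q|$ of a matrix, are taken entrywise. The spectral radius is $\rho(\cdot)$. A matrix $R$ is irreducible if the directed graph with edges $\{(i,j):R_{ij}\neq0\}$ is strongly connected. For a norm $\ph$ on a space $W$, the subdifferential $\partial\ph(x)$ is the set of linear forms $\nu$ on $W$ with $\nu\leq\ph$ and $\nu(x)=\ph(x)$. It is nonempty, compact and convex.

\section{Setting and main result}\label{S-main}

Throughout, $R$ is a real $d\times d$ matrix with $R_{ii}=1$, and $Q=\II-R$. Any matrix with positive diagonal is brought to this form by rescaling its columns.

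\begin{definition}[Skorokhod problem]\label{D-SP}
An \emph{input} is a continuous $f:[0,\infty)\to\Rd$ with $f(0)\in\Rd_+$. A \emph{solution} for $f$ is a pair $(z,y)$ of continuous $\Rd_+$-valued functions such that $y(0)=0$, each $y_i$ is non-decreasing, and
\[
z=f+Ry,\qquad \int_0^\infty z_i\,dy_i=0\quad\text{for } i\in\calI .
\]
We let $\calU_d$ be the set of matrices $R$ for which every input has exactly one solution.
\end{definition}

The projection onto $\{x_i=0\}$ along the $i$th direction of reflection is
\[
\Pi_i x\df x-x_i\,Re_i .
\]
Let $\calP$ be the set of all finite products of $\Pi_1,\ldots,\Pi_d$, including $\II$.

\begin{condition}\label{cond1}
$\rho(P)\leq1$ for every $P\in\calP$.
\end{condition}

\begin{condition}\label{cond2}
If $J\subset\calI$, $v\in\Rd$ vanishes outside $J$, and $Rv$ vanishes on $J$, then $Rv=0$.
\end{condition}

\begin{theorem}\label{Thm-main}
The following hold.
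\begin{itemize}
\item[(a)] $R\in\calU_d$ if and only if $\det R\neq0$ and Condition~\ref{cond1} holds.
\item[(b)] Any two solutions with the same input have the same component $z$ if and only if Conditions~\ref{cond1} and \ref{cond2} hold.
\item[(c)] Fix $d\geq682$. No algorithm decides whether a given rational matrix $R$ belongs to $\calU_d$, even if $R+R^T$ is known to be positive definite. Moreover, $\calU_d$ is not semialgebraic.
\end{itemize}
\end{theorem}

Parts (a) and (b) are proved in Sections~\ref{S-uni} and \ref{S-test}, and part (c) in Section~\ref{S-und}. We have not tried to minimize the dimension in (c).

We record two elementary facts. First, after a permutation of $\calI$, the matrix $R$ is block lower triangular with irreducible diagonal blocks $R^1,\ldots,R^b$. Every $P\in\calP$ is then block lower triangular, and its $l$th diagonal block is the product obtained by keeping only the projections of $R^l$. Hence Condition~\ref{cond1} holds for $R$ if and only if it holds for each $R^l$. Second, let
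\begin{equation}\label{GS}
G_i\df\II-e_ie_i^TR,\qquad\text{so that}\qquad RG_i=\Pi_iR .
\end{equation}
The map $G_i$ replaces the coordinate $p_i$ of a vector $p$ by $(Qp)_i$ and leaves the other coordinates unchanged. We call it the \emph{update} of coordinate $i$.

\subsection{Some consequences}

\begin{corollary}\label{Cor}
\begin{itemize}
\item[(i)] If $\rho(|Q|)\leq1$, then Condition~\ref{cond1} holds. Thus in this case $R\in\calU_d$ if and only if $\det R\neq0$.
\item[(ii)] If $R_{ij}\geq0\geq R_{ji}$ for all $i<j$ and $\rho(|Q|)>1$, then $R\notin\calU_d$.
\item[(iii)] $\calU_d$ is invariant under transposition and under conjugation by nonsingular diagonal matrices.
\end{itemize}
\end{corollary}

\begin{proof}
For (i) we may assume that $R$ is irreducible. By the Perron--Frobenius theorem there is a positive vector $w$ with $w^T|Q|\leq w^T$. No $\Pi_i$ increases the norm $\sum_jw_j|x_j|$, which gives Condition~\ref{cond1}.

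In (ii), $Q=L-U$ with $L,U\geq0$ strictly lower and upper triangular. By continuity, $\rho(L+U/\lambda)=1$ for some $\lambda>1$, so $(L+U/\lambda)p=p$ for some $p\neq0$. Then $G_d\cdots G_1p=-(\II-L)^{-1}Up=-\lambda p$. By \eqref{GS}, either $R$ is singular or Condition~\ref{cond1} fails.

For (iii), the projections of $R^T$ are the matrices $G_i^T=(R^{-1}\Pi_iR)^T$. For diagonal $\Theta$, those of $\Theta R\Theta^{-1}$ are $\Theta\Pi_i\Theta^{-1}$.
\end{proof}

\begin{remark}
For $d=2$ the product $\Pi_1\Pi_2$ has the eigenvalue $R_{12}R_{21}$. Hence $\calU_2=\{-1\leq R_{12}R_{21}<1\}$, in agreement with \cite{BB,M}. For $d=3$, the matrix with columns $(1,1,0)$, $(1,1,1)$, $(0,0,1)$ is completely-$\calS$ and has $\rho(|Q|)=1$, but it violates Condition~\ref{cond2} with $v=(-1,1,0)$. So in the critical case even $z$ need not be unique.
\end{remark}

\section{Proof of Theorem~\ref{Thm-main}(a) and (b)}\label{S-uni}

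We call a locally Lipschitz function $p:[0,\infty)\to\Rd$ a \emph{difference path} for $R$ if
\begin{equation}\label{diff}
p(0)=0,\qquad (Rp)_i\,\dot p_i\leq0\quad\text{a.e., for all } i\in\calI .
\end{equation}
The following reformulation is due to Mandelbaum \cite{M}.

\begin{lemma}\label{L-diff}
If $(z,y)$ and $(z',y')$ are solutions for the same input, then $p=y-y'$ is a difference path after a change of time, and $z-z'=Rp$. Every difference path arises in this way.
\end{lemma}

\begin{proof}
Use $t+\sum_i(y_i(t)+y_i'(t))$ as the new time. Then $y$ and $y'$ are Lipschitz, and almost everywhere
\[
(z_i-z_i')(\dot y_i-\dot y_i')=-z_i\dot y_i'-z_i'\dot y_i\leq0 .
\]
Conversely, given $p$, let $y=\int_0^\cdot\dot p^+$, $y'=\int_0^\cdot\dot p^-$, $z=(Rp)^+$ and $z'=(Rp)^-$. By \eqref{diff}, both pairs are solutions for the input $z-Ry=z'-Ry'$.
\end{proof}

\begin{lemma}\label{L-nec}
If Condition~\ref{cond1} or Condition~\ref{cond2} fails, there is a difference path with $Rp\not\equiv0$.
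\end{lemma}

\begin{proof}
If $v$ violates Condition~\ref{cond2}, take $p(t)=tv$.

Suppose next that $P=\Pi_{i_r}\cdots\Pi_{i_1}$ has an eigenvalue $\lambda$ with $|\lambda|>1$. Choose a complex eigenvector $u$ with nonzero real part, and put $x^n=\mathrm{Re}(\lambda^{-n}u)$ for $n\geq0$. Then $Px^{n+1}=x^n$. Join $x^{n+1}$ to $x^n$ by the polygon with vertices $x^{n+1},\ \Pi_{i_1}x^{n+1},\ \Pi_{i_2}\Pi_{i_1}x^{n+1},\ldots$, and traverse each of its $r$ edges at constant speed in time $|\lambda|^{-n}$. The speeds are bounded uniformly in $n$, and the total time $T$ is finite. Concatenating the polygons gives a Lipschitz path $\Delta$ with $\Delta(0)=0$ and $\Delta(T)=x^0\neq0$. Keep it constant after time $T$.

On an edge of the $n$th polygon, from $x$ to $\Pi_ix$, set $\dot p=-|\lambda|^nx_ie_i$, and set $\dot p=0$ after time $T$. Then $\dot p$ is bounded and $\dot\Delta=R\dot p$, so $p=\int_0^\cdot\dot p$ satisfies $Rp=\Delta$. On the same edge $\Delta_i=(1-\theta)x_i$ with $\theta\in[0,1]$, and \eqref{diff} follows.
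\end{proof}

The converse rests on the next theorem, which is proved in Section~\ref{S-test}.

\begin{theorem}\label{test-f}
Let $R$ be irreducible and satisfy Condition~\ref{cond1}. Suppose that $\det R\neq0$ or that Condition~\ref{cond2} holds. Then there is a norm $\ph$ on the range $W$ of $R$ such that, for every $x\in W$, some $\nu\in\partial\ph(x)$ satisfies
\begin{equation}\label{sign}
\nu(Re_i)\ \begin{cases}\geq0&\text{if } x_i\geq0,\\ \leq0&\text{if } x_i\leq0,\end{cases}
\qquad\text{for all } i\in\calI .
\end{equation}
\end{theorem}

\begin{lemma}\label{L-suf}
Let Condition~\ref{cond1} hold, and suppose that $\det R\neq0$ or that Condition~\ref{cond2} holds. Then $Rp\equiv0$ for every difference path $p$.
\end{lemma}

\begin{proof}
Suppose first that $R$ is irreducible, and let $\ph$ be given by Theorem~\ref{test-f}. Fix $t>0$ at which \eqref{diff} holds and both $p$ and $\ph(Rp)$ are differentiable. Take $\nu$ as in \eqref{sign} for $x=Rp(t)$. The function $\ph(Rp)-\nu(Rp)$ is nonnegative and vanishes at $t$. Therefore
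\[
\frac{d}{dt}\ph(Rp(t))=\sum_{i\in\calI}\dot p_i(t)\,\nu(Re_i).
\]
The terms with $x_i=0$ vanish by \eqref{sign}. The others are nonpositive by \eqref{sign} and \eqref{diff}. Since $\ph(Rp)$ is locally Lipschitz and starts from $0$, we get $Rp\equiv0$.

In general, use the block triangular form. Each block $R^l$ inherits the hypotheses. Write $p=p^1+\cdots+p^b$, where $p^l$ is supported on the $l$th block, and suppose that $Rp^j\equiv0$ for $j<l$. On the $l$th block we then have $Rp=R^lp^l$. So $p^l$ is a difference path for $R^l$, and $R^lp^l\equiv0$ by the first step. Either of the two alternative hypotheses now gives $Rp^l\equiv0$, and we conclude by induction on $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm-main}(a) and (b)]
Part (b) follows from Lemmas~\ref{L-diff}--\ref{L-suf}.

Let $R\in\calU_d$. Condition~\ref{cond1} holds by (b). If $Rv=0$, then $p(t)=tv$ is a difference path, so $v=0$ by Lemma~\ref{L-diff}. Thus $\det R\neq0$.

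Conversely, let $\det R\neq0$ and let Condition~\ref{cond1} hold. By Lemma~\ref{L-suf} every difference path vanishes, so each input has at most one solution. Taking $p(t)=tv$ again, we see that no $v\neq0$ satisfies $v_i(Rv)_i\leq0$ for all $i$. This means that $R$ is a $P$-matrix. Hence $R$ is completely-$\calS$, that is, each principal submatrix maps some positive vector to a positive vector \cite[Section~3.3]{CPS}. For such a matrix every continuous input has a solution \cite{BEK}.
\end{proof}

\section{Construction of a test function}\label{S-test}

In this section $R$ satisfies the hypotheses of Theorem~\ref{test-f}. Note that $\Pi_iW\subset W$ for all $i$.

\subsection{A convex body}

We define
\[
B\df\text{the closed convex hull of }\{\pm PRe_i: P\in\calP,\ i\in\calI\}.
\]
Invariant norms for bounded matrix semigroups go back to Rota and Strang \cite{RS}, and the use of traces to bound an irreducible semigroup is classical; see \cite{BW,RR}. For our generators the argument is short.

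\begin{lemma}\label{L-body}
$B$ is a compact, convex, symmetric neighborhood of the origin in $W$, and $\Pi_iB\subset B$ for all $i\in\calI$.
\end{lemma}

\begin{proof}
Since $B\subset W$ contains the vectors $\pm Re_i$, which span $W$, only boundedness needs proof. The matrices $\Lambda_i=Re_ie_i^T=\II-\Pi_i$ and their products lie in the linear span of $\calP$, and
\[
\Lambda_{i_0}\Lambda_{i_1}\cdots\Lambda_{i_l}=R_{i_0i_1}\cdots R_{i_{l-1}i_l}\,Re_{i_0}e_{i_l}^T .
\]
By irreducibility, for all $i,j$ we can therefore write $Re_ie_j^T$ as a finite sum $\sum_hc_hP_h$ with $P_h\in\calP$. For any $P\in\calP$, Condition~\ref{cond1} gives
\[
|(PRe_i)_j|=|\Tr(PRe_ie_j^T)|\leq\sum_h|c_h|\,|\Tr(PP_h)|\leq d\sum_h|c_h| .
\]
This bound does not depend on $P$.
\end{proof}

\subsection{Choice of a normal}

\begin{proof}[Proof of Theorem~\ref{test-f}]
Let $\ph(x)=\inf\{\lambda>0:x\in\lambda B\}$ for $x\in W$. By Lemma~\ref{L-body}, this is a norm and $\ph\circ\Pi_i\leq\ph$. Fix $x\in W$. For every $\nu\in\partial\ph(x)$,
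\[
x_i\,\nu(Re_i)=\nu(x)-\nu(\Pi_ix)\geq\ph(x)-\ph(\Pi_ix)\geq0 .
\]
This is \eqref{sign} for the indices with $x_i\neq0$. It remains to choose $\nu$ so that $\nu(Re_i)=0$ for all $i$ in $I=\{i:x_i=0\}$, which we may assume nonempty.

Choose $J=\{j_1,\ldots,j_r\}\subset I$ such that the columns $Re_j$, $j\in J$, form a basis of the span of $\{Re_i:i\in I\}$. The coordinate forms $e_j^T$, $j\in J$, are linearly independent on $W$. This is clear if $W=\Rd$. Under Condition~\ref{cond2}, the independence of the chosen columns shows that $(R_{ij})_{i,j\in J}$ is nonsingular. So the rows of $R$ indexed by $J$ are independent, which is the assertion.

For $j\in J$ we have $\Pi_jx=x$, and hence $\nu\mapsto\nu\circ\Pi_j$ maps $\partial\ph(x)$ into itself. By Brouwer's theorem the composition of these $r$ maps has a fixed point $\nu_0\in\partial\ph(x)$. Put
\[
\nu_l=\nu_{l-1}\circ\Pi_{j_l}=\nu_{l-1}-\nu_{l-1}(Re_{j_l})\,e_{j_l}^T,\qquad 1\leq l\leq r .
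\]
Since $\nu_r=\nu_0$, linear independence forces $\nu_{l-1}(Re_{j_l})=0$ for every $l$. Hence all the $\nu_l$ equal $\nu_0$. Thus $\nu_0(Re_j)=0$ for $j\in J$, and therefore for $j\in I$.
\end{proof}

\begin{remark}\label{R-corner}
For irreducible $R$, the proofs above show that $z$ is unique for all inputs if and only if a norm with property \eqref{sign} exists. Unlike the test function in \cite{BISW}, it cannot in general be chosen differentiable away from the origin. If $d=2$ and $R_{12}=-R_{21}=1$, then $\Pi_1e_1=e_2$ and $\Pi_2e_2=-e_1$. By the computation in Lemma~\ref{L-suf}, $\ph$ is non-increasing along the closed polygon $e_1,e_2,-e_1,-e_2,e_1$. So $\ph$ is a multiple of $|x_1|+|x_2|$.
\end{remark}

\section{Proof of Theorem~\ref{Thm-main}(c)}\label{S-und}

Fix $n=8$ and $k=15$. An \emph{instance} is a tuple $M=(M_1,\ldots,M_k)$ of $n\times n$ matrices with entries in $[-1,1]$. The \emph{value} of a word $j_1\ldots j_r$ over $\{1,\ldots,k\}$ is $e_n\cdot M_{j_r}\cdots M_{j_1}e_1$. We call $M$ \emph{negative} if no word has positive value. We call $M$ \emph{positive} if there is a word of positive value whose proper prefixes all have value zero and whose consecutive letters are distinct. By Lemma~\ref{L-A}, no algorithm separates these two kinds of instances.

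\begin{theorem}\label{T-red}
There is an affine map $M\mapsto R(M)$, with rational coefficients, into the $682\times682$ matrices with unit diagonal, with the following properties. For every instance, $R(M)+R(M)^T$ is positive definite. Condition~\ref{cond1} holds for $R(M)$ if $M$ is negative, and fails if $M$ is positive.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Thm-main}(c)]
Add an identity block to $R(M)$ to reach dimension $d$. By Theorems~\ref{Thm-main}(a) and \ref{T-red}, the resulting matrix lies in $\calU_d$ if $M$ is negative and does not if $M$ is positive. Lemma~\ref{L-A}(i) gives undecidability. If $\calU_d$ were semialgebraic, its preimage along the polynomial curve $M(\tau)$ of Lemma~\ref{L-A}(ii) would be a finite union of points and intervals. This is impossible, since it contains all the numbers $1/(l+\frac12)$ and none of the numbers $1/l$, $l\geq1$.
\end{proof}

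The rest of the section proves Theorem~\ref{T-red}. We replace each coordinate of the critical planar example in Remark~\ref{R-corner} by a large group of coordinates, and perturb. A sequence of updates loses a fixed fraction of the amplitude unless it sweeps through the two groups in turn. Within a sweep, certain pairs of coordinates can be updated in either order at no loss. These choices spell out a word, whose value is then added to the amplitude.

\subsection{Sweeps and gates}

Let $\Gamma$ be a set of $1+k+k(n+1)=151$ \emph{gates}: a \emph{start gate} $*$, the \emph{leaders} $j$, and the \emph{followers} $(j,i)$, where $1\leq j\leq k$ and $0\leq i\leq n$. A vector $x\in\R^m$, $m=341$, consists of two coordinates for each gate and $1+n+2k=39$ \emph{memory} coordinates. Let $E$ be the $m\times m$ matrix which exchanges the two coordinates of each gate and vanishes on the memory. Let $\JJ x=\av{x}\Ir$.

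We use two small positive rational parameters, $\al=\beta^2$ with $\beta$ rational, and $\eps$. First $\al$ is chosen small, and then $\eps$ is chosen small depending on $\al$. The constants $C$ and $O(\cdot)$ are absolute, while $C_\al$ and $O_\al(\cdot)$ may depend on $\al$. No constant or parameter depends on the instance.

On pairs $(x,x')\in\R^m\times\R^m$ we take $R=\II-Q$ with
\begin{equation}\label{Q}
Q=\begin{pmatrix}-\al E&F\\-H&0\end{pmatrix},\qquad
H=\JJ+\beta(\II-\JJ),\qquad F=(\II+\al E)KH^{-1},
\end{equation}
where $K$ is chosen below. A \emph{sweep} of $x$ is a finite sequence of updates of coordinates of $x$ in which each coordinate occurs at least once. Sweeps of $x'$ are defined in the same way. A \emph{round} is a sweep of $x'$ followed by a sweep of $x$.

Let us compute the effect of a round. Its first sweep sets $x'=-Hx$. The common fixed point of the updates in its second sweep is $x^*=(\II+\al E)^{-1}Fx'=-Kx$. Updating a memory coordinate annihilates that coordinate of the deviation from $x^*$. On a gate, the two updates act on this deviation by the idempotent matrices
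\[
U_1=\begin{pmatrix}0&-\al\\0&1\end{pmatrix},\qquad
U_2=\begin{pmatrix}1&0\\-\al&0\end{pmatrix}.
\]
So the round maps $x$ to $-Kx+\mathbf T(\II+K)x$. Here $\mathbf T$ is block diagonal, vanishes on the memory, and on each gate equals
\[
T_0=U_2U_1=\begin{pmatrix}0&-\al\\0&\al^2\end{pmatrix},\qquad
T_1=U_1U_2=\begin{pmatrix}\al^2&0\\-\al&0\end{pmatrix},
\]
or a longer alternating product, whose norm is at most $\al^2$. The choices on different gates can be made independently.

Let $\mathbf T_0$ correspond to the choice $T_0$ on every gate. Given a matrix $A$, define $K$ by
\begin{equation}\label{K}
\II+A=(\II-\mathbf T_0)(\II+K).
\end{equation}
If $(-1)^\ell\xi(\ell)$ denotes the value of $x$ after $\ell$ rounds, then $\xi(\ell)+\xi(\ell-1)=(\II-\mathbf T)(\II+K)\xi(\ell-1)$. That is,
\begin{equation}\label{round}
\xi(\ell)=A\xi(\ell-1)+\mathbf D(\ell)\bigl(\xi(\ell-1)+A\xi(\ell-1)\bigr),
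\end{equation}
where $\mathbf D=(\mathbf T_0-\mathbf T)(\II-\mathbf T_0)^{-1}$. The matrix $\mathbf D(\ell)$ vanishes on the memory. Its block $D^\gam(\ell)$ on a gate $\gam$ is of one of three types:
\begin{equation}\label{types}
0,\qquad D_1=\al\begin{pmatrix}0&-1\\1&0\end{pmatrix}+O(\al^2),\qquad
\al\begin{pmatrix}0&-1\\0&0\end{pmatrix}+O(\al^2),
\end{equation}
with $D_1=(T_0-T_1)(\II-T_0)^{-1}$.

For $t\in\R^2$ define the \emph{gain} $g(t)=t_1+t_2$ and the \emph{output} $o(t)=(t_2-t_1)/(2\al(1+\al))$. Put
\[
v=(\II-T_0)\binom11=\binom{1+\al}{1-\al^2},\qquad
v'=\frac{1}{2\al(1-\al)}(\II-T_0)\binom{1}{-1}.
\]
A direct computation gives $D_1v=\al(1+\al)(-1,1)$ and $D_1v'=(\frac12,\frac12)$. Therefore
\begin{equation}\label{gate}
g(D_1v)=0,\quad o(D_1v)=1,\qquad g(D_1v')=1,\quad o(D_1v')=0 .
\end{equation}

\subsection{Construction of $R(M)$}

We introduce linear coordinates $(s,q,t)$ for $\xi\in\R^m$. Let $s$ be the mean of the memory coordinates. Let $q=(\zeta,a,c)\in\R^n\times\R^k\times\R^k$ list the differences between the other memory coordinates and the first one. Write the part of $\xi$ on the gate $\gam$ as $Z^\gam(s,q)+t^\gam$, where, with $\zeta_0\df0$,
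\[
Z^*=Z^j=sv,\qquad Z^{j,i}=(s+\eps\zeta_i)v+\eps c_jv' .
\]
Abbreviate $o^\gam=o(t^\gam)$, and let $b^j\in\R^n$ have the entries $o^{j,i}-o^{j,0}$, $1\leq i\leq n$. Define the \emph{net gain}
\[
N=\sum_{\gam\in\Gamma}g(t^\gam)-\frac{(n+1)\eps^2}{2}\sum_{j=1}^ka_j .
\]
We let $A$ be the linear map $(s,q,t)\mapsto(\hat s,\hat q,0)$ given by
\begin{equation}\label{A}
\begin{aligned}
\hat s&=s+N/m+\eps\zeta_n, &\qquad
\hat\zeta&=\eps^3\Bigl(o^*e_1+\sum_{j=1}^kM_jb^j\Bigr),\\
\hat a_j&=\eps o^j, &
\hat c_j&=\eps^2o^j-\eps a_j-\eps^2s/2 .
\end{aligned}
\end{equation}
Formulas \eqref{Q}, \eqref{K} and \eqref{A} define $R(M)$. It has unit diagonal and is affine in $M$ with rational coefficients.

As $\eps\to0$, the matrix $A$ converges, uniformly in $M$, to the matrix which puts $\hat s$ in each memory coordinate and $\hat sv$ on each gate, where $\hat s=s+m^{-1}\sum_\gam g(\xi^\gam-sv)$. Since $v=(1,1)+O(\al)$, this $\hat s$ equals $\av{\xi}+O(\al)\norm{\xi}$. Thus $\norm{A-\JJ}\leq C\al$ for small $\eps$, and hence $\norm{K-\JJ}\leq C\al$. Also $F-\JJ=((\II+\al E)K-\JJ)H^{-1}$ and $\norm{H^{-1}}\leq C/\beta$. We conclude that
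\begin{equation}\label{near}
\norm{A-\JJ}\leq C\al,\qquad
\left\lVert Q-\begin{pmatrix}0&\JJ\\-\JJ&0\end{pmatrix}\right\rVert\leq\eta\df C\beta .
\end{equation}
The last block matrix is skew-symmetric, so $R+R^T$ is positive definite for small $\beta$. In particular $R$ is nonsingular, and by \eqref{GS} we may test Condition~\ref{cond1} on products of updates.

Consider a sequence satisfying \eqref{round}. Its memory $(s,q)$ evolves by \eqref{A}. With $w(\ell)=s(\ell)+s(\ell-1)$, its gates evolve by
\begin{equation}\label{t}
t^\gam(\ell)=D^\gam(\ell)\Bigl(Z^\gam\bigl(w(\ell),q(\ell)+q(\ell-1)\bigr)+t^\gam(\ell-1)\Bigr).
\end{equation}
We call $\gam$ \emph{regular} at time $\ell$ in two cases: if $D^\gam(\ell)=0$, or if $D^\gam(\ell)=D_1$ and $D^\gam(\ell-1)=0$. We put $\theta^\gam(\ell)=0$ in the first case and $\theta^\gam(\ell)=1$ in the second.

\begin{lemma}\label{L-alg}
Suppose that all gates are regular at the times $\ell-3,\ldots,\ell$. Then
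\begin{equation}\label{N}
N(\ell)=-\eps^3\sum_{j,i}\Bigl(\tfrac12w(\ell-1)\,\bigl|\theta^{j,i}(\ell)-\theta^j(\ell-1)\bigr|
+w(\ell-3)\,\theta^{j,i}(\ell)\,\theta^j(\ell-3)\Bigr).
\end{equation}
If in addition
\begin{equation}\label{match}
\theta^{j,i}(\ell)=\theta^j(\ell-1)\quad\text{for all } j,i,
\end{equation}
then
\begin{equation}\label{zeta}
\zeta(\ell+1)=\eps^3\theta^*(\ell)w(\ell)e_1+\eps^4\sum_{j=1}^k\theta^j(\ell-1)M_j\bigl(\zeta(\ell)+\zeta(\ell-1)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a regular gate, the term $t^\gam(\ell-1)$ does not contribute to \eqref{t}. By \eqref{gate}, a regular start gate or leader has gain $0$ and output $\theta^\gam(\ell)w(\ell)$. A regular follower has
\begin{align*}
g(t^{j,i}(\ell))&=\eps\,\theta^{j,i}(\ell)\bigl(c_j(\ell)+c_j(\ell-1)\bigr),\\
o^{j,i}(\ell)&=\theta^{j,i}(\ell)\bigl(w(\ell)+\eps\zeta_i(\ell)+\eps\zeta_i(\ell-1)\bigr).
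\end{align*}
The formulas for the outputs give \eqref{zeta}. By \eqref{A}, $a_j(\ell)=\eps o^j(\ell-1)$ and
\[
c_j(\ell)+c_j(\ell-1)=\eps^2\bigl(o^j(\ell-1)-o^j(\ell-3)-\tfrac12w(\ell-1)\bigr).
\]
Now write $N=\sum_{j,i}\bigl(g(t^{j,i})-\eps^2a_j/2\bigr)$, and use $\theta\theta'-(\theta+\theta')/2=-|\theta-\theta'|/2$ for $\theta,\theta'\in\{0,1\}$. This gives \eqref{N}.
\end{proof}

\subsection{Positive instances}

\begin{lemma}\label{L-pos}
If $M$ is positive, then $R(M)$ violates Condition~\ref{cond1}.
\end{lemma}

\begin{proof}
Let $\bar\xi$ have the coordinates $s=1$, $\zeta=0$, $a=0$, $c=-\eps^2\Ir/2$, $t=0$. Then $A\bar\xi=\bar\xi$. Put $\xi(\ell)=\bar\xi$ and $\mathbf D(\ell)=0$ for $\ell\leq0$. Let $j_1\ldots j_r$ be a word as in the definition of a positive instance. Choose the block $D_1$ on the start gate at time $1$, on the leader $j_h$ at time $2h$, and on all the followers $(j_h,i)$ at time $2h+1$, for $1\leq h\leq r$. Choose the block $0$ in all other cases.

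All gates are regular at all times, and \eqref{match} always holds. Since $j_h\neq j_{h-1}$, \eqref{N} gives $N\equiv0$. By \eqref{zeta},
\[
\zeta(2h+2)=2\eps^{3+4h}M_{j_h}\cdots M_{j_1}e_1\quad\text{for } 0\leq h\leq r,
\]
and $\zeta$ vanishes at all other times. Thus $s$ equals $1$ up to time $2r+2$, and equals $\lambda\df1+\eps\zeta_n(2r+2)>1$ afterwards. By \eqref{A}, $\xi(2r+4)=\lambda\bar\xi$.

The product of the updates in these $2r+4$ rounds annihilates all vectors $(0,x')$, and maps $(\bar\xi,0)$ to a vector with first component $\lambda\bar\xi$. So it has the eigenvalue $\lambda$.
\end{proof}

\subsection{Negative instances}

We first show that rounds cannot raise the amplitude appreciably.

\begin{lemma}\label{L-rounds}
Let $M$ be negative. Let $\xi(0),\ldots,\xi(L)$ satisfy \eqref{round}, with $\norm{\xi(\ell)}\leq1$ and $\av{\xi(\ell)}\geq3/4$ for all $\ell$. Then $\av{\xi(L)}\leq\av{\xi(0)}+C\al$, where $C$ does not depend on $L$.
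\end{lemma}

\begin{proof}
By \eqref{round}, \eqref{types} and \eqref{near}, for $\ell\geq1$ we have
\begin{equation}\label{crude}
\xi(\ell)=\av{\xi(\ell-1)}\Ir+O(\al),\qquad t^\gam(\ell)=O(\al).
\end{equation}
Hence $s(\ell)=\av{\xi(\ell)}+O(\al)$ for $\ell\geq1$, and $1\leq w(\ell)\leq2$ for $\ell\geq2$. Also $\norm{q(\ell)}\leq2$. In view of \eqref{crude}, it suffices to assume $L>6$ and prove $s(L)-s(6)\leq\al$.

We claim that if $\gam$ is not regular at a time $\ell\geq3$, then
\begin{equation}\label{loss}
g(t^\gam(\ell))\leq-\al^2/2 .
\end{equation}
By \eqref{t}, $t^\gam(\ell)=D^\gam(\ell)\bigl(w(\ell)v+t^\gam(\ell-1)\bigr)+O_\al(\eps)$. If $D^\gam(\ell)$ is of the third type in \eqref{types}, the gain is $-\al w(\ell)+O(\al^2)+O_\al(\eps)$. Otherwise $D^\gam(\ell)=D_1$ and $D^\gam(\ell-1)\neq0$. The same formula at time $\ell-1$ then shows that $t^\gam(\ell-1)$ equals $\al w(\ell-1)(-1,1)$ or $\al w(\ell-1)(-1,0)$, up to $O(\al^2)+O_\al(\eps)$. Since $g(D_1v)=0$ and $g(D_1t)=\al(t_1-t_2)+O(\al^2\norm{t})$, the gain is at most $-\al^2w(\ell-1)+O(\al^3)+O_\al(\eps)$. In both cases \eqref{loss} follows.

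Let $\chi(\ell)$ be the indicator that some gate is not regular at time $\ell$. For $\ell\geq6$ put $\bar\chi(\ell)=\chi(\ell-3)+\cdots+\chi(\ell)$, and let $\chi'(\ell)$ be the indicator that $\bar\chi(\ell)=0$ but \eqref{match} fails. The gain of a regular gate is $O(\eps)$. Combining \eqref{loss} with \eqref{N}, we obtain
\begin{equation}\label{Nbound}
N(\ell)\leq-\tfrac12\al^2\chi(\ell)+C\eps\bar\chi(\ell)-\tfrac12\eps^3\chi'(\ell),\qquad \ell\geq6 .
\end{equation}

Let $\calK\subset\R^n$ be the closed convex cone generated by $e_1$ and all vectors $M_{j_r}\cdots M_{j_1}e_1$. It is invariant under every $M_j$. Since $M$ is negative, the last coordinate is nonpositive on $\calK$. Therefore $\zeta_n(\ell)\leq\delta(\ell)\df\dist(\zeta(\ell),\calK)$. By \eqref{A}, $\delta(\ell)\leq\norm{\zeta(\ell)}\leq C_\al\eps^3$ for all $\ell\geq1$. When $\bar\chi(\ell)=\chi'(\ell)=0$, \eqref{zeta} gives $\delta(\ell+1)\leq C\eps^4(\delta(\ell)+\delta(\ell-1))$. So in all cases
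\[
\delta(\ell+1)\leq\tfrac14\bigl(\delta(\ell)+\delta(\ell-1)\bigr)+C_\al\eps^3\bigl(\bar\chi(\ell)+\chi'(\ell)\bigr),\qquad 6\leq\ell<L .
\]
Let $X$ and $X'$ be the sums of $\chi$ and $\chi'$ over $6\leq\ell<L$. The corresponding sum of $\bar\chi$ is at most $4X+6$. Summing the last display yields
\[
\sum_{\ell=6}^{L-1}\delta(\ell)\leq C_\al\eps^3(1+X+X').
\]
Together with \eqref{A} and \eqref{Nbound}, this gives
\[
s(L)-s(6)\leq\Bigl(C_\al\eps-\frac{\al^2}{2m}\Bigr)X+\Bigl(C_\al\eps^4-\frac{\eps^3}{2m}\Bigr)X'+C_\al\eps .
\]
For small $\eps$ the right-hand side is at most $\al$.
\end{proof}

It remains to deal with updates in an arbitrary order.

\begin{lemma}\label{L-neg}
If $M$ is negative, every product of the updates of $R(M)$ has norm at most $2$.
\end{lemma}

\begin{proof}
Suppose not. Take a finite trajectory along which the norm grows by a factor greater than $2$, stop it when the norm first reaches its maximum, and rescale. We get a trajectory which starts with norm at most $1/2$, always has norm at most $1$, and whose last update writes a number of modulus $1$.

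Divide the updates into \emph{phases} $1,\ldots,\bar h$, the maximal runs of updates within one of the two groups $x,x'$. During phase $h$ the other group is constant; let $\mu_h$ be the modulus of its mean. By \eqref{near}, a number written into $x$ is within $\eta$ of $\av{x'}$, and a number written into $x'$ is within $\eta$ of $-\av{x}$. In particular $\mu_{\bar h}\geq1-\eta$. Put $\kappa=1/(4m^3)$. We may assume that $\eta<\kappa/2$.

We claim that
\begin{equation}\label{claim}
\mu_h\geq1-\kappa\ \Longrightarrow\ h\geq2,\ \text{ phase $h-1$ is a sweep, and }\ \mu_h\leq\mu_{h-1}+\eta .
\end{equation}
Let $u$ be the group which is constant in phase $h$, and let $u'$ be the other group. Change their signs so that $\av{u}=\mu_h$ in phase $h$, and so that updates of $u$ write $\av{u'}$ up to an error $\eta$. Then updates of $u'$ write $-\av{u}$ up to an error $\eta$. In phase $h$, every entry of $u$ is at least $1-m\kappa>1/2$. So every entry of $u$ has been updated earlier, and $h\geq2$.

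For each entry of $u$, consider its last update before phase $h$. Let $\tau_1$ and $\tau_2$ be the earliest and the latest of these times. The number written at $\tau_2$ is at least $1-m\kappa$. So at that time $\av{u'}\geq1-m\kappa-\eta$, and every entry of $u'$ is at least $1-m^2\kappa-m\eta$. On the other hand, between $\tau_1$ and $\tau_2$ one entry of $u$ is positive, and hence $\av{u}\geq-1+1/m$. An update of $u'$ in this interval would write a number no larger than
\[
1-1/m+\eta<1-m^2\kappa-m\eta ,
\]
and the last such number would still be present at time $\tau_2$. Hence $u'$ is not updated between $\tau_1$ and $\tau_2$. So phase $h-1$ updates every entry of $u$, and the numbers it writes have modulus at most $\mu_{h-1}+\eta$. This proves \eqref{claim}.

Let $h_0$ be the least index such that $\mu_h\geq1-\kappa$ for all $h\in[h_0,\bar h]$. By \eqref{claim}, the phases $h_0-1,\ldots,\bar h-1$ are sweeps, and $\mu_{h_0}<1-\kappa+\eta$. In particular $h_0<\bar h$. Let $h_1\leq h_0+1$ and $h_2\geq\bar h-1$ be the first and the last phase in $[h_0,\bar h]$ which update $x'$. The values of $x$ in the phases $h_1,h_1+2,\ldots,h_2$ are linked by rounds. With alternating signs, they therefore form a sequence satisfying \eqref{round}. Its means have modulus at least $1-\kappa$. By \eqref{crude}, which uses only $\norm{\xi}\leq1$, they have a common sign, and we may take it to be positive. Lemma~\ref{L-rounds} gives $\mu_{h_2}\leq\mu_{h_1}+C\al$. Hence
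\[
1-\eta\leq\mu_{\bar h}\leq\mu_{h_2}+\eta\leq\mu_{h_1}+\eta+C\al\leq1-\kappa+3\eta+C\al .
\]
Since $\eta=C\beta$ and $\al=\beta^2$, this is false for small $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-red}]
Fix $\beta$, and then $\eps$, so small that the finitely many requirements above are met. If $M$ is negative, Lemma~\ref{L-neg} bounds all powers of any product of updates, so Condition~\ref{cond1} holds. If $M$ is positive, it fails by Lemma~\ref{L-pos}. The other assertions were verified in the construction.
\end{proof}

\appendix
\section{}

The encoding below is standard; compare \cite{BC,P}. We use the following theorem of Matiyasevich and S\'enizergues \cite{MS}. Given seven pairs $(u_j,v_j)$ of words over a two-letter alphabet, it is undecidable whether $u_{j_1}\cdots u_{j_r}=v_{j_1}\cdots v_{j_r}$ for some nonempty sequence of indices.

\begin{lemma}\label{L-A}
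\begin{itemize}
\item[(i)] No algorithm decides whether a rational instance, known to be either positive or negative, is positive.
\item[(ii)] There is a family of instances $M(\tau)$, $0<\tau\leq1$, polynomial in $\tau$, which is positive for $\tau=1/l$ and negative for $\tau=1/(l+\frac12)$, for all integers $l\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $7\times7$ matrices $B_1,\ldots,B_7$ and $b\in\R^7$, put
\[
M_j=M_{j+7}=\begin{pmatrix}B_j&0\\0&0\end{pmatrix}\quad(1\leq j\leq7),\qquad
M_{15}=\begin{pmatrix}0&0\\b^T&0\end{pmatrix},
\]
and multiply these matrices by a positive rational number to bring their entries into $[-1,1]$. A word can have nonzero value only if the letter $15$ occurs at its end and nowhere else. The duplicated letters allow us to avoid consecutive repetitions. So the instance is positive if $b\cdot B_{j_r}\cdots B_{j_1}e_1>0$ for some word, and it is negative otherwise.

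Consider vectors $(1,U,V,U^2,UV,V^2,S)$, among which $e_1$ corresponds to $U=V=S=0$. An affine substitution in $(U,V)$, together with $S\mapsto1$, acts on them by a $7\times7$ matrix.

For (i), take the alphabet $\{1,2\}$. Let $[u]$ be the integer with decimal expansion $u$, and $|u|$ the length of $u$. Let $B_j$ be the matrix of the substitution
\[
U\mapsto10^{|u_j|}U+[u_j],\qquad V\mapsto10^{|v_j|}V+[v_j],\qquad S\mapsto1,
\]
and let $b$ represent $S-2(U-V)^2$. This quantity is positive exactly when the sequence of indices is nonempty and the two concatenations agree.

For (ii), let every $B_j$ be the matrix of $U\mapsto U+\tau$, $V\mapsto1$, $S\mapsto1$. Let $b$ represent $\tau^2S/8-(U-V)^2$, and use the factor $1/2$. The empty word gives $0$, and a word of length $r\geq1$ gives $\tau^2/8-(r\tau-1)^2$. This is positive if $\tau=1/l$ and $r=l$. It is negative for all $r\geq1$ if $\tau=1/(l+\frac12)$.
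\end{proof}

\end{document}
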